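\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Oo}{\mathscr{O}}
\newcommand{\Ff}{\mathscr{F}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\bar}{\overline}
\renewcommand{\tilde}{\widetilde}

\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
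\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
Artin showed that a smooth variety in characteristic zero is covered by open subsets which are $K(\pi,1)$ for the \'etale topology. Analogues are known in characteristic $p$, for rings of integers, and for generic fibers of log smooth schemes in mixed characteristic. We prove that the statement fails everywhere on arithmetic schemes of higher dimension: no affine scheme of dimension at least two, flat and of finite type over $\ZZ$, is a $K(\pi,1)$ for all finite coefficients. If such a scheme is normal, its second homotopy group is not even finitely generated as a module over the fundamental group. We also prove that the fundamental group of a normal separated scheme, flat and of finite type over $\ZZ_p$, is finitely presented. Both results come from counting singular points on covers of the affine line.
\end{abstract}

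\title[Non-existence of $K(\pi,1)$-neighborhoods]{Non-existence of $K(\pi,1)$-neighborhoods and finiteness theorems for arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
We study the first two \'etale homotopy groups of a scheme which is flat and of finite type over $\ZZ$ or over a discrete valuation ring of mixed characteristic, without inverting the residue characteristic. There are two main results. In relative dimension at least one, such a scheme has no small $K(\pi,1)$-neighborhoods (Theorem~\ref{main}, see \ref{intro:main}). Over $\ZZ_p$ and in the normal case, its fundamental group is finitely presented (Theorem~\ref{fp}, see \ref{intro:fp}).

\subsection{}
By a \emph{cover} we mean a finite \'etale surjective map. A noetherian scheme $X$ is a \emph{$K(\pi,1)$ for $p$-torsion coefficients} if every class in $H^i(X,\Ff)$, where $i>0$ and $\Ff$ is a locally constant constructible sheaf killed by a power of $p$, vanishes on some cover of $X$. For connected $X$ this says that the cohomology of these sheaves is the cohomology of $\pi_1(X)$. We call $X$ a \emph{$K(\pi,1)$} if the condition holds for every prime $p$, invertible on $X$ or not. For connected normal $X$, this is equivalent to the vanishing of the higher \'etale homotopy groups \cite[\S4]{AchingerWild}.

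\subsection{}\label{intro:known}
Artin proved that a smooth variety in characteristic zero has a basis of open subsets which are $K(\pi,1)$ \cite[Exp.~XI]{SGA4}. With a view towards $p$-adic Hodge theory, Faltings \cite[Lemma~2.1]{Faltings} showed that a smooth scheme over a mixed characteristic discrete valuation ring is covered by open subsets whose \emph{generic fibers} are $K(\pi,1)$. Achinger \cite{Achinger} extended this, with \'etale neighborhoods, to log smooth schemes with smooth generic fiber. He later proved \cite{AchingerWild} that every connected affine $\FF_p$-scheme is a $K(\pi,1)$, and that so are $\Spec B$ and $\Spec B[1/p]$ for every noetherian ring $B$ which is henselian along $p$.

Much less is known about schemes of finite type over $\ZZ$ or $\ZZ_p$ themselves. In dimension one, Schmidt \cite{Schmidt} showed that for odd $p$ every point of the spectrum of a ring of integers, including a point of residue characteristic $p$, has a basis of neighborhoods whose pro-$p$ homotopy types are $K(\pi,1)$. In dimension two, H\"ubner \cite{Hubner} constructed \'etale neighborhoods on arithmetic surfaces over $p$-adic rings which become $K(\pi,1)$ after completion at suitable classes of finite groups of order prime to $p$. She also observed that Artin's elementary fibrations are not available in the arithmetic setting.

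\subsection{}\label{intro:main}
These results suggest that Artin's theorem should hold for arithmetic schemes. For example, let $X$ be a smooth affine curve over $\ZZ_p$. Its generic fiber, its special fiber, its henselization along the special fiber, and the generic fiber of that henselization are all $K(\pi,1)$. Our first result shows that, unless the special fiber is empty, $X$ itself never is.

\begin{theorem*}[\ref{main}+\ref{maincor}]
Let $R$ be a Dedekind domain of characteristic zero, and let $\pp\subseteq R$ be a maximal ideal of residue characteristic $p>0$. Let $X$ be a quasi-affine scheme, flat and of finite type over $R$, whose fiber over $\pp$ has positive dimension. Then $H^2(X,\FF_p)$ has an infinite-dimensional subspace which injects into $H^2(V,\FF_p)$ for every cover $V\to X$.

In particular, $X$ is not a $K(\pi,1)$ for $p$-torsion coefficients. If $X$ is normal and connected, $\pi_2(X)$ is not finitely generated as a profinite $\pi_1(X)$-module.
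\end{theorem*}

Thus on an irreducible arithmetic scheme of dimension at least two, no point has a basis of $K(\pi,1)$-neighborhoods, for the Zariski or for the \'etale topology. Smoothness does not help. Neither does pro-$p$ completion, so Schmidt's theorem has no analogue in higher dimension at the points of residue characteristic $p$.

That $H^2(X,\FF_p)$ is infinite is no surprise, given the description of $p$-adic vanishing cycles by Bloch and Kato \cite{BlochKato}. The difficulty is to control all covers $V$ at once, since their degrees are unbounded and they may be wildly ramified at infinity.

\subsection{}\label{intro:fp}
The same method shows that the fundamental group is small.

\begin{theorem*}[\ref{fp}]
Let $X$ be a connected normal scheme which is separated, flat and of finite type over $\ZZ_p$. Then $\pi_1(X)$ is a finitely presented profinite group.
\end{theorem*}

Finite generation is clear, because $\pi_1(X)$ is a quotient of $\pi_1(X_{\QQ_p})$. The issue is the kernel. It contains the images of the inertia groups along the special fiber, which are absolute Galois groups of fields with imperfect residue fields.

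The closest earlier results concern varieties over algebraically closed fields of characteristic $p$. Esnault, Shusterman and Srinivas \cite{ESS} proved finite presentation of the tame fundamental group in the presence of a good compactification, and Lara, Srinivas and Stix \cite{LSS} proved it for the fundamental group of a proper scheme. Our theorem has no properness, compactification or tameness hypothesis. It has the following global consequence, in the spirit of the finiteness theorems of Katz and Lang \cite{KatzLang} but in cohomological degree two.

\begin{theorem*}[\ref{global}+\ref{globalcor}]
Let $X$ be a connected normal scheme which is separated, flat and of finite type over $\ZZ$. Then $H^2(\pi_1(X),M)$ is finite for every finite $\pi_1(X)$-module $M$. For every prime $p$, the maximal pro-$p$ quotient of $\pi_1(X)$ is a finitely presented pro-$p$ group.
\end{theorem*}

\subsection{}\label{intro:method}
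All of this rests on the existence of \emph{test sets} (Theorem~\ref{test}). Let $A$ be a complete discrete valuation ring of mixed characteristic with algebraically closed residue field, and let $K$ be its fraction field. For a sufficiently small smooth $A$-scheme $X$, we exhibit a finite set $\Sigma\subseteq X(A)$ with the following property: for \emph{every} cover $V\to X$, a $\ZZ/p$-torsor on $V_K$ which is trivial at the points above $\Sigma$ extends to $V$.

For curves the reason is a count. If the torsor is ramified along the special fiber but trivial above $\Sigma$, its normal model must have many singular points. Each singular point contributes to the genus of the generic fiber, and that genus is bounded by the Riemann--Hurwitz formula. Both estimates are linear in $\deg(V/X)$, so the degree cancels.

Several ingredients have precedents. Comparing singularities of a degree $p$ cover with the genus of its generic fiber is a familiar technique in the study of reduction of covers, see e.g.\ \cite{Saidi}. Pointwise criteria for extending a local system to a smooth model are due to Cadoret and Tamagawa (see \cite[\S4]{Gatine}), and there are analogues for crystalline local systems due to Guo and Yang \cite{GuoYang}. Corollary~\ref{allpoints} is a criterion of this kind, for which we claim no novelty. What we need is a single finite set serving infinitely many covers. Finally, the principle that only abelian layers matter for finite presentation is Lubotzky's \cite{Lubotzky}, and our use of alterations is in the spirit of \cite{LSS}.

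\subsection{Outline}
Section~\ref{s:prelim} collects general facts. Sections~\ref{s:sing} and \ref{s:test} contain the geometry: the count of singular points and the construction of test sets. Non-existence of $K(\pi,1)$-neighborhoods is proved in Section~\ref{s:main}, which ends with a discussion of what is left open. Section~\ref{s:fp} proves finite presentation, and Section~\ref{s:global} deduces the results over $\ZZ$. These last two sections do not depend on Section~\ref{s:main}.

\section{Fundamental groups and second cohomology}\label{s:prelim}

Here we recall how $H^2$ of a scheme is related to its homotopy groups, and record what we need about presentations of profinite groups. Cohomology of schemes is \'etale cohomology, and base points are omitted.

\subsection{}\label{hopf}
Let $X$ be a connected noetherian scheme, and let $\tilde X$ be the inverse limit of its pointed connected covers. Let $M$ be a finite $\pi_1(X)$-module, viewed as a locally constant sheaf. Since $H^1(\tilde X,M)=0$, the Hochschild--Serre spectral sequence gives an exact sequence
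\begin{equation}\label{hopfseq}
0\to H^2(\pi_1(X),M)\to H^2(X,M)\to H^2(\tilde X,M)^{\pi_1(X)}.
\end{equation}
So $H^2(\pi_1(X),M)$ is the subgroup of classes which vanish on some cover. If $X$ is normal, its \'etale homotopy groups are profinite \cite[Theorem~11.1]{ArtinMazur}, and the Hurewicz theorem identifies the last term of \eqref{hopfseq} with the group $\Hom_{\pi_1(X)}(\pi_2(X),M)$ of continuous equivariant homomorphisms.

\subsection{}\label{presentations}
For profinite groups, generation is meant topologically. A closed normal subgroup $N\subseteq G$ is \emph{normally finitely generated} if it is the closed normal closure in $G$ of a finite set. The group $G$ is \emph{finitely presented} if it is the quotient of a free profinite group of finite rank by such a subgroup.

Lubotzky's criterion \cite[Theorem~0.3]{Lubotzky} states that a finitely generated $G$ is finitely presented if and only if there is a constant $C$ such that $\dim H^2(G,M)\leq C\dim M$ for all finite-dimensional representations $M$ over finite prime fields. In particular, $H^2(G,M)$ is then finite for every finite module $M$. Finite presentation passes to quotients by normally finitely generated subgroups, and it is stable under extensions \cite[\S2]{ESS}.

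\begin{lemma}\label{groups}
\begin{enumerate}[(a)]
\item A perfect profinite group is the closed normal closure of one element.
\item Let $K$ be a henselian discretely valued field of characteristic zero with finite residue field. Then its absolute Galois group $G_K$ is finitely presented, and the inertia subgroup is normally finitely generated in $G_K$.
\item For $K$ as in (b) and a smooth connected separated $K$-scheme $U$ of finite type, $\pi_1(U)$ is finitely presented.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The quotient of a finite perfect group by the intersection of its maximal normal subgroups is a product of nonabelian simple groups. An element with nontrivial image in each factor lies in no maximal normal subgroup, so it generates normally. The profinite case follows by compactness.

(b) The group $G_K$ does not change under completion, and is finitely generated by \cite[7.4.1]{NSW}. Local duality gives $\dim H^2(G_K,M)=\dim H^0(G_K,M^\vee(1))\leq\dim M$, so Lubotzky's criterion applies. Write a finite set of generators as $\tau_i\varphi^{a_i}$, where $\varphi$ is a Frobenius element, $a_i\in\widehat\ZZ$, and $\tau_i$ is in the inertia subgroup. The quotient of $G_K$ by the normal closure of the $\tau_i$ is procyclic and surjects onto $\widehat\ZZ$. Hence this normal closure is the inertia subgroup.

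(c) The group is an extension of $G_{K'}$, for a finite extension $K'/K$, by the fundamental group of a smooth variety over $\bar K$. The latter is the profinite completion of the fundamental group of a finite CW complex.
\end{proof}

\section{Singular points of covers of the affine line}\label{s:sing}

We prove two complementary statements about normal models of covers. Proposition~\ref{count} bounds the number of their singular points, and Lemma~\ref{local} will be used to produce such points.

\subsection{}\label{setup}
Let $A$ be a complete discrete valuation ring with uniformizer $\varpi$, fraction field $K$ of characteristic zero, and algebraically closed residue field $k$ of characteristic $p>0$. A point of a scheme is \emph{singular} if its local ring is not regular.

Let $X$ be a smooth $A$-scheme of finite type and $Y_K\to X_K$ a cover. We write $Y$ for the normalization of $X$ in $Y_K$; it is finite over $X$. The cover \emph{extends to $X$} if $Y\to X$ is \'etale. By purity of the branch locus \cite[Exp.~X, 3.1]{SGA1}, it is enough to check this at the generic points of $Y_k$.

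The cover \emph{splits at} $x\in X(A)$ if its fiber over $x_K$ is a disjoint union of copies of $\Spec K$. As $A$ is strictly henselian, a cover which extends to $X$ splits at every point of $X(A)$.

\begin{proposition}\label{count}
Let $F\in A[t]$ be a polynomial of degree at most $n$ which is not divisible by $\varpi$, and let $W=\Spec A[t][1/F]$. If $Y_K\to W_K$ is a cover of degree $r$, then $Y$ has at most $(n+1)r$ singular points.
\end{proposition}

\begin{proof}
We may assume that $Y$ is connected. It is a normal surface with regular generic fiber, so its singular points are finitely many closed points of $Y_k$. Let $s$ be their number. We use resolution of singularities, Castelnuovo's criterion and intersection theory on arithmetic surfaces, as in \cite[\S\S8.3, 9.1, 9.3]{Liu}.

Take the minimal resolution of the normalization of $\PP^1_A$ in the function field of $Y$, and let $Y'$ be the preimage of $Y$ in it. Contract $(-1)$-curves disjoint from $Y'$ for as long as there are any. The result is a regular proper flat $A$-curve $\Cc$ containing $Y'$ as an open subscheme. Its special fiber $\Cc_k=\sum m_iE_i$ is connected, since $A$ is henselian. Let $\omega$ be the relative dualizing sheaf. The map $\Cc_K\to\PP^1_K$ has degree $r$ and at most $n+1$ geometric branch points, so the Riemann--Hurwitz formula gives
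\begin{equation}\label{rh}
\sum_i m_i\,(\omega\cdot E_i)=\deg\omega_{\Cc_K}\leq (n+1)r-2r.
\end{equation}
By adjunction, $\omega\cdot E_i=2p_a(E_i)-2-E_i^2$.

Call $E_i$ \emph{principal} if it is the closure of the strict transform of a component of $Y_k$. Principal components exist, because $W_k$ is nonempty. Their multiplicities are the ramification indices of $Y$ over the generic point of $W_k$, and so have sum at most $r$.

A non-principal $E_i$ is either disjoint from $Y'$ or contracted by $Y'\to Y$. In both cases it is not a $(-1)$-curve, by construction. Also $E_i^2<0$, since $\Cc_k$ is connected and has another component. Therefore $\omega\cdot E_i\geq0$.

For a principal $E_i$, the equality $E_i\cdot\Cc_k=0$ gives
\[
m_i\,(\omega\cdot E_i)\geq-2m_i-m_iE_i^2=-2m_i+\sum_{j\neq i}m_j\,(E_i\cdot E_j).
\]
The fiber of $Y'\to Y$ over a singular point $y$ is a connected union of curves $E_j$, by Zariski's main theorem. It meets the strict transform of any component of $Y_k$ through $y$. Distinct singular points thus give distinct pairs $(i,j)$ with $E_i$ principal, $j\neq i$ and $E_i\cdot E_j\geq1$. Hence the left side of \eqref{rh} is at least $s-2r$.
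\end{proof}

\begin{lemma}\label{local}
Let $h:X\to\AA^d_A$ be \'etale of finite type, let $Y_K\to X_K$ be a cover, and let $y\in Y(k)$ be a regular point of $Y$. Let $x_0,\ldots,x_d\in X(A)$ be sections through the image of $y$ such that
\[ h(x_i)=h(x_0)+\varpi e_i\qquad(1\leq i\leq d), \]
where $e_1,\ldots,e_d$ is the standard basis. If $Y_K$ splits at $x_0,\ldots,x_d$, then $Y\to X$ is \'etale at $y$.
\end{lemma}

\begin{proof}
The finite map $Y\to X$ is flat at $y$, since the two local rings are regular of the same dimension. The pullback of $Y$ along $x_i$ is a disjoint union of finite local $A$-schemes, and the one containing $y$ is flat. It therefore has a point in its generic fiber, and this point is $K$-rational by assumption. Its closure is a section $y_i\in Y(A)$ through $y$ which lifts $x_i$.

The existence of $y_0$ shows that $\varpi$ is not in the square of the maximal ideal at $y$. So $Y_k$ is regular at $y$, and $Y$ is smooth over $A$ there. Choose an isomorphism $\widehat\Oo_{Y,y}\simeq A[[z_1,\ldots,z_d]]$ for which $y_0$ is the origin. The map $Y\to\AA^d_A$ is given by a tuple of power series $g(z)$; let $J$ be its Jacobian matrix at the origin. The section $y_i$ has coordinates $\varpi w_i$ with $w_i\in A^d$, and
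\[ \varpi e_i=g(\varpi w_i)-g(0)\equiv\varpi Jw_i\pmod{\varpi^2}. \]
Thus $J$ is invertible modulo $\varpi$. So $Y\to\AA^d_A$, and hence $Y\to X$, is \'etale at $y$.
\end{proof}

\begin{corollary}\label{allpoints}
Let $X$ be \'etale and of finite type over $\AA^d_A$. A cover of $X_K$ which splits at every point of $X(A)$ extends to $X$.
\end{corollary}

\begin{proof}
As $Y$ is normal, each component of $Y_k$ contains a closed point at which $Y$ is regular. Sections $x_i$ as in Lemma~\ref{local} exist by Hensel's lemma. So $Y\to X$ is \'etale at that point, and hence at the generic point of the component.
\end{proof}

\section{Test sets}\label{s:test}

The aim of this section is to replace $X(A)$ in Corollary~\ref{allpoints} by a finite set which does not depend on the cover. We do so for covers whose ramification along the special fiber lies in a solvable normal subgroup. As in \cite[\S5]{Achinger}, we work with maps to affine space which are finite on each fiber, without being finite.

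\begin{definition}\label{frame}
Let $R$ be a discrete valuation ring and $X$ a separated $R$-scheme of finite type. A \emph{frame of type $(n,D)$} on $X$ is an \'etale map
\[ h:X\to W=\Spec R[t_1,\ldots,t_d][1/F], \]
where $F$ has degree at most $n$ and nonzero reduction, such that the map of generic fibers is finite of degree at most $D$, and the map of special fibers is finite and surjective.
\end{definition}

\begin{lemma}\label{frameexists}
Let $R$ be a henselian discrete valuation ring of characteristic zero with perfect residue field. Let $X$ be a normal scheme, flat and of finite type over $R$, and let $\xi$ be a generic point of its special fiber. There exist a finite extension of discrete valuation rings $R\subseteq R'$, a connected framed $R'$-scheme $X'$ whose special fiber is irreducible with generic point $\xi'$, and a quasi-finite $R$-morphism $X'\to X$ sending $\xi'$ to $\xi$.
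\end{lemma}

\begin{proof}
The residue field of $\xi$ is finitely generated over the perfect residue field of $R$. So Epp's theorem (\cite{Epp}, \cite[Tag 09F9]{Stacks}) provides $R'$ such that the normalization of $X\otimes_RR'$ has reduced special fiber at a point $\xi'$ above $\xi$. This normalization is of finite type because $R$ is excellent. It is smooth over $R'$ at $\xi'$ because the residue field of $R'$ is perfect.

Choose a connected affine neighborhood of $\xi'$ with irreducible special fiber and an \'etale map $h$ to $\AA^d_{R'}$. On each of the two fibers, $h$ is finite outside a hypersurface. Take $F$ with nonzero reduction which vanishes on both hypersurfaces, and let $X'$ be the preimage of $\{F\neq0\}$.
\end{proof}

\subsection{}\label{testdef}
Let $A$ be as in \ref{setup}, and let $h:X\to W$ be a frame of type $(n,D)$ over $A$. Choose a finite set $S_0\subseteq A$ of elements with distinct residues such that
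\begin{equation}\label{size}
\#S_0>n+2p(n+1)D,
\end{equation}
and put $S=S_0\cup(S_0+\varpi)$. We call
\[ \Sigma=\{x\in X(A)\,:\,h(x)\in S^d\} \]
a \emph{test set} for $X$. It is finite because $h$ is quasi-finite.

\begin{theorem}\label{test}
In the situation of \ref{testdef}, let $Y_K\to X_K$ be a torsor under a finite group $\Gamma$. Suppose that $Y_K/M$ extends to $X$ for some solvable normal subgroup $M\subseteq\Gamma$. If $Y_K$ splits at every point of $\Sigma$, then $Y_K$ extends to $X$.
\end{theorem}

\noindent\emph{Proof.}

\subsubsection{}
If $M$ is nontrivial, it has a proper characteristic subgroup $M'$ with $M/M'$ elementary abelian. The torsor $Y_K/M'$ also splits on $\Sigma$. By induction on the order of $M$, we may therefore assume that $M$ is an $\FF_\ell$-vector space for some prime $\ell$.

Put $V=Y/M$. By assumption this is a cover of $X$, of degree $\nu=\#(\Gamma/M)$. In particular $V$ is smooth over $A$, and $Y_K\to V_K$ is an $M$-torsor.

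\subsubsection{}\label{average}
We first treat the case $d=1$. Suppose that $Y_K$ does not extend. Then $Y\to X$ fails to be \'etale at some point above the generic point of a connected component $X_0$ of $X_k$. Since $\Gamma$ permutes the points above that generic point transitively, it fails to be \'etale at all of them. So for every connected component $T$ of $V\times_XX_0$, the inertia group $I_T\subseteq M$ of $Y\to V$ at the generic point of $T$ is nonzero.

For each $T$, at least half of the homomorphisms $\alpha:M\to\FF_\ell$ are nonzero on $I_T$. We average over $\alpha$, giving $T$ the weight $\deg(T/X_0)$. This yields an $\alpha$ for which
\[ V_0=\bigcup_{\alpha(I_T)\neq0}T \]
has degree at least $\nu/2$ over $X_0$. Then $V_0\to W_k$ is a cover of degree at least $\nu/2$.

Let $Z=Y/\ker\alpha$. It is normal and finite of degree $\ell$ over $V$. The map $Z\to V$ is not \'etale at any point above $V_0$. Indeed, such a point lies on a component of $Z_k$ which dominates some $T\subseteq V_0$, and the map is not \'etale at the generic point of that component.

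\subsubsection{}\label{manysing}
At least $\#S_0-n$ elements $s\in S_0$ satisfy $F(s)\in A^\times$. Fix such an $s$, and a point $v\in V_0(k)$ above its residue. Since $V\to W$ is \'etale, $s$ and $s+\varpi$ lift to sections of $V$ through $v$. Their images in $X$ belong to $\Sigma$, so $Z_K\to V_K$ splits at both. By Lemma~\ref{local} and \ref{average}, every point of $Z$ above $v$ is singular. Thus $Z$ has at least
\[ (\#S_0-n)\,\nu/2>0 \]
singular points.

\subsubsection{}\label{contradiction}
If $\ell\neq p$, then $Z\to V$ is tamely ramified along the regular divisor $V_k$. By Abhyankar's lemma \cite[Exp.~XIII, \S5]{SGA1}, \'etale locally on $V$ it is either split or obtained by adjoining an $\ell$-th root of $\varpi$. So $Z$ is regular, which contradicts \ref{manysing}.

If $\ell=p$, then $Z_K\to W_K$ is a cover of degree at most $p\nu D$. The normal scheme $Z$ is separated and quasi-finite over $W$. By Zariski's main theorem, it is an open subscheme of the normalization of $W$ in $Z_K$. Proposition~\ref{count} now gives
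\[ (\#S_0-n)\,\nu/2\leq(n+1)\,p\nu D, \]
which contradicts \eqref{size}. This settles the case $d=1$.

\subsubsection{}
Let $d$ be arbitrary. For $0\leq j\leq d$, let $\Sigma_j$ be the set of $x\in X(A)$ such that the last $d-j$ coordinates of $h(x)$ lie in $S$. We show by induction on $j$ that $Y_K$ splits on $\Sigma_j$. For $j=0$ this is the hypothesis.

Let $j\geq1$ and $x\in\Sigma_j$. Let $L\simeq\AA^1_A$ be the line through $h(x)$ on which only the $j$-th coordinate varies. Since $F(h(x))$ is a unit, $F|_L$ has nonzero reduction. So $X_L=h^{-1}(L\cap W)\to L\cap W$ is a frame of type $(n,D)$ in relative dimension one. Its test set, formed with the same $S$, is contained in $\Sigma_{j-1}$. By the case $d=1$, the restriction of $Y_K$ extends to $X_L$, and therefore splits at $x$.

As $\Sigma_d=X(A)$, Corollary~\ref{allpoints} finishes the proof. \hfill$\qed$

\begin{corollary}\label{testcor}
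In the situation of \ref{testdef}, assume that $X$ is connected. Let $V\to X$ be any cover, and let $\chi\in H^1(V_K,\FF_p)$. Suppose that $v^*\chi=0$ in $H^1(K,\FF_p)$ for every $v\in V(A)$ lying above $\Sigma$. Then $\chi$ comes from $H^1(V,\FF_p)$.
\end{corollary}

\begin{proof}
Let $\nu$ be the degree of $V\to X$, and let $P\to V_K$ be a torsor with class $\chi$. Let $Y_K\to X_K$ parametrize the $\nu$-tuples of points of $P$ whose images are the $\nu$ distinct points of a fiber of $V_K\to X_K$. This is a torsor under $\Gamma=\FF_p^\nu\rtimes\mathfrak{S}_\nu$.

Its quotient by $M=\FF_p^\nu$ parametrizes orderings of the fibers of $V_K\to X_K$, and so extends to $X$. The hypothesis says that $P\to X_K$ splits on $\Sigma$, hence so does $Y_K$. By Theorem~\ref{test}, $Y_K$ extends to $X$. Then so does its quotient $P$, and the extension is an $\FF_p$-torsor over $V$.
\end{proof}

\section{\texorpdfstring{Non-existence of $K(\pi,1)$-neighborhoods}{Non-existence of K(pi,1)-neighborhoods}}\label{s:main}

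We attach a class in $H^2(-,\FF_p)$ to every regular function. We then choose functions whose classes vanish on a test set but not at the generic point of the special fiber. Corollary~\ref{testcor} will show that no cover kills such a class.

\subsection{A universal class}\label{universal}
For a scheme $T$, write $H^2_p(T)$ for the second cohomology group of $\FF_p$ with supports in $T\otimes\FF_p$. It is contravariant in $T$, and there is a functorial exact sequence
\begin{equation}\label{loc}
H^1(T,\FF_p)\to H^1(T[1/p],\FF_p)\xrightarrow{\ \partial\ }H^2_p(T)\to H^2(T,\FF_p).
\end{equation}

Fix a primitive $p$-th root of unity $\zeta$, use it to identify $\mu_p$ with $\FF_p$ over $\ZZ[\zeta,1/p]$, and put $\lambda=\zeta-1$. Let $\Omega\subseteq\AA^1_\ZZ$ be the open subset on which the norm of $1+\lambda t$ from $\ZZ[\zeta][t]$ to $\ZZ[t]$ is invertible. This norm is congruent to $1$ modulo $p$, so $\Omega$ contains $\AA^1_{\FF_p}$.

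Let $\theta\in H^1(\Omega[1/p],\FF_p)$ be the trace of the Kummer class of $1+\lambda t$ along the cover $\Omega\otimes\ZZ[\zeta,1/p]\to\Omega[1/p]$. The pullback of $\theta$ to this cover is the sum of the conjugates of that Kummer class. Taking into account the action on $\mu_p$, it is the Kummer class of
\[ u(t)=\prod_{i=1}^{p-1}\bigl(1+(\zeta^i-1)t\bigr)^{i^*},\qquad 0<i^*<p,\quad ii^*\equiv1\pmod p. \]
Since $\zeta^i-1\equiv i\lambda$ modulo $\lambda^2$ and $\sum ii^*\equiv-1$ modulo $p$, we have
\begin{equation}\label{uexp}
u(t)\in1-\lambda t+\lambda^2t\,\ZZ[\zeta][t].
\end{equation}

By excision $H^2_p(\AA^1_\ZZ)=H^2_p(\Omega)$, and we let $c=\partial\theta$ in this group. For $a\in\Gamma(T,\Oo_T)$, we denote by $c(a)\in H^2_p(T)$ the pullback of $c$ along $a:T\to\AA^1_\ZZ$.

Suppose that $T$ is the spectrum of a strictly henselian discrete valuation ring of residue characteristic $p$, whose fraction field $L$ contains $\QQ(\zeta)$. Then $\partial$ in \eqref{loc} is an isomorphism, and every $a:T\to\AA^1_\ZZ$ factors through $\Omega$. So in this case
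\begin{equation}\label{stalk}
H^2_p(T)\simeq L^\times/L^{\times p},\qquad c(a)\longmapsto u(a).
\end{equation}

\begin{theorem}\label{main}
Let $R$ be a Dedekind domain of characteristic zero, and let $\pp\subseteq R$ be a maximal ideal of residue characteristic $p>0$. Let $X$ be flat and of finite type over $R$. Assume that there is an $f\in\Gamma(X,\Oo_X)$ whose value at some generic point of $X\otimes_RR/\pp$ is transcendental over $R/\pp$. Then there is an infinite-dimensional subspace of $H^2(X,\FF_p)$ which injects into $H^2(V,\FF_p)$ for every cover $V\to X$.
\end{theorem}

\noindent\emph{Proof.}

\subsubsection{}
Choose a ring $A$ as in \ref{setup} which dominates $R_\pp$, contains $\zeta$, and whose residue field $k$ is an algebraic closure of $R/\pp$. Apply Lemma~\ref{frameexists} to the normalization of $(X\otimes_RA)_{\mathrm{red}}$, at a generic point of the special fiber where $f$ is transcendental over $k$. After replacing $A$ with a finite extension, we get a connected framed $A$-scheme $X'$ and an $R$-morphism $X'\to X$. The fiber $X'_k$ is irreducible, and the value of $f$ at its generic point $\xi'$ is transcendental over $k$. Fix a test set $\Sigma\subseteq X'(A)$.

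\subsubsection{}\label{classes}
The residues of the finitely many elements $f(x)\in A$, for $x\in\Sigma$, are algebraic over $R/\pp$. So there is a monic $b\in R[t]$ with $b(f(x))\in\varpi A$ for all $x\in\Sigma$. Let $N$ be the $\varpi$-adic valuation of $\lambda$, and set
\[ a_m(t)=b(t)^{pN}\,t^{pm+1}\in R[t]\qquad(m\geq0). \]
Let $E$ be the $\FF_p$-vector space with basis $\varepsilon_0,\varepsilon_1,\ldots$, and define a linear map
\[ \gamma:E\to H^2_p(X),\qquad\gamma(\varepsilon_m)=c(a_m(f)). \]

For $x\in\Sigma$ we have $a_m(f(x))\in\lambda^pA$, so $u(a_m(f(x)))\in1+\lambda^{p+1}A$ by \eqref{uexp}. Every element of $1+\lambda^{p+1}A$ is a $p$-th power, by Hensel's lemma applied to the polynomial $((1+\lambda y)^p-1)/\lambda^p$. Thus \eqref{stalk} gives
\begin{equation}\label{vanish}
x^*\gamma(\varepsilon)=0\quad\text{for all }x\in\Sigma\text{ and }\varepsilon\in E.
\end{equation}

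\subsubsection{}\label{generic}
Let $B'$ be a strict henselization of $\Oo_{X',\xi'}$, with fraction field $L'$. We claim that the kernel $E_0$ of the composition
\[ E\xrightarrow{\ \gamma\ }H^2_p(X)\to H^2_p(\Spec B')\simeq L'^\times/L'^{\times p} \]
is finite.

Choose $t_1=f,t_2,\ldots,t_d\in\Oo_{X',\xi'}$ lifting a transcendence basis of the residue field over $k$. Then $A[t_1,\ldots,t_d]_{(\varpi)}\subseteq\Oo_{X',\xi'}$ is an extension of discrete valuation rings. The extension of fraction fields is finite, because $X'$ has relative dimension $d$. Let $B\subseteq B'$ be the strict henselization of the smaller ring, with fraction field $L$. Then $L'/L$ is finite, so by Kummer theory $L^\times/L^{\times p}\to L'^\times/L'^{\times p}$ has finite kernel. It is therefore enough to show that the elements $u(a_m(t_1))$ are linearly independent in $L^\times/L^{\times p}$.

Consider a finite product $w=\prod u(a_m(t_1))^{n_m}$, with $0\leq n_m<p$ not all zero. By \eqref{uexp},
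\[ w\equiv1-\lambda a\pmod{\lambda^2},\qquad a=b(t_1)^{pN}\sum_m n_mt_1^{pm+1}. \]
The reduction $\bar a$ has nonzero derivative with respect to $t_1$. So it is not a $p$-th power in the residue field of $B$, which is a separable closure of $k(t_1,\ldots,t_d)$. In particular $a$ is a unit.

Suppose that $w=(1+y)^p$ with $y\in B$, and write $y=\varpi^jy_0$ with $y_0$ a unit. Recall that $p$ has valuation $(p-1)N$. If $j\geq N$, then $w\equiv1$ modulo $\lambda^p$, which is false. If $j<N$, then $y^p$ is the unique term of smallest valuation in the expansion of $(1+y)^p-1$. Hence $\lambda=\varpi^{pj}\lambda_0$ with $\lambda_0\in A^\times$, and $\bar a=-\bar y_0^{\,p}/\bar\lambda_0$. As $k$ is perfect, $\bar a$ is then a $p$-th power. This contradiction proves the claim.

\subsubsection{}
Let $V\to X$ be a cover, and let $\varepsilon\in E$ be such that $\gamma(\varepsilon)$ maps to zero in $H^2(V,\FF_p)$. We show that $\varepsilon\in E_0$.

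Put $V'=V\times_XX'$. By \eqref{loc}, the pullback of $\gamma(\varepsilon)$ to $H^2_p(V')$ equals $\partial\chi$ for some $\chi\in H^1(V'_K,\FF_p)$. If $v\in V'(A)$ lies above $\Sigma$, then $\partial(v^*\chi)=0$ by \eqref{vanish}. Since $\partial$ is injective for $\Spec A$, we get $v^*\chi=0$. By Corollary~\ref{testcor}, $\chi$ comes from $H^1(V',\FF_p)$, so $\partial\chi=0$. The map $\Spec B'\to X'$ lifts to $V'$, because $B'$ is strictly henselian. Hence $\gamma(\varepsilon)$ vanishes in $H^2_p(\Spec B')$, that is, $\varepsilon\in E_0$.

Choose a complement $E_1$ of $E_0$ in $E$. It is infinite-dimensional by \ref{generic}, and we have shown that it injects into $H^2(V,\FF_p)$ for every $V$. Its image in $H^2(X,\FF_p)$ is the required subspace. \hfill$\qed$

\begin{corollary}\label{maincor}
Let $R$, $\pp$ and $p$ be as in Theorem~\ref{main}. Let $U$ be flat and of finite type over $R$, with positive-dimensional fiber over $\pp$. Assume that $U$ is quasi-affine, or more generally that it admits a quasi-finite map to an affine $R$-scheme of finite type. Then the conclusion of Theorem~\ref{main} holds for $U$. Moreover:
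\begin{enumerate}[(a)]
\item $U$ is not a $K(\pi,1)$ for $p$-torsion coefficients;
\item if $U$ is connected, the completion of its \'etale homotopy type at a full class of finite groups containing $\ZZ/p$ is not a $K(\pi,1)$;
\item if $U$ is normal and connected, $\pi_2(U)$ is not finitely generated as a profinite $\pi_1(U)$-module.
\end{enumerate}
\end{corollary}

\begin{proof}
On a positive-dimensional component of the fiber, some coordinate function of the affine scheme is transcendental over $R/\pp$. So Theorem~\ref{main} applies, and (a) follows. If the completion in (b) were a $K(\pi,1)$, every class in $H^2(U,\FF_p)$ would vanish on a cover \cite[Proposition~1.2]{Hubner}. For (c), the group $\Hom_{\pi_1(U)}(\pi_2(U),\FF_p)$ is infinite by \ref{hopf}.
\end{proof}

In particular, let $X$ be irreducible, flat and of finite type over $\ZZ$, of dimension at least two. Every nonempty $U$ which is \'etale and of finite type over an affine open subset of $X$ has a positive-dimensional fiber over almost every prime, and over every prime in its image. So no such $U$ is a $K(\pi,1)$.

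\subsection{Remarks}\label{remarks}
Some hypothesis like the existence of $f$ is needed. By proper base change, a smooth proper curve of positive genus over $\ZZ_p$ has the same covers and the same cohomology as its special fiber, so it is a $K(\pi,1)$.

Theorem~\ref{main} is compatible with the positive results for henselian pairs recalled in \ref{intro:known}. The class $c(a)$ maps to zero in the cohomology of $a^{-1}(\Omega)$, which is a Zariski neighborhood of the fiber over $p$. But passing to this neighborhood adds to the boundary, the bound \eqref{size} grows, and other classes survive.

We have not addressed coefficients which are invertible on $X$, the case treated for surfaces in \cite{Hubner}. We also do not know whether Theorem~\ref{test} holds without the solvability assumption. The next section avoids this question by means of Lemma~\ref{groups}(a).

\section{Finite presentation of the fundamental group}\label{s:fp}

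We work over a henselian base, which need not be complete, because this is what Section~\ref{s:global} requires. The proof treats framed, regular and normal schemes in turn.

\begin{theorem}\label{fp}
Let $R$ be a henselian discrete valuation ring of characteristic zero with finite residue field. Let $X$ be a connected normal scheme which is separated, flat and of finite type over $R$. Then $\pi_1(X)$ is finitely presented.
\end{theorem}

\noindent\emph{Proof.}

\subsubsection{}\label{fp:framed}
Write $X_\eta$ for the generic fiber, $\Pi=\pi_1(X_\eta)$, and $N$ for the kernel of the surjection $\Pi\to\pi_1(X)$. We first show that \emph{if $X$ has a frame, then $N$ is normally finitely generated}.

Let $A$ be the completion of the strict henselization $R^{sh}$. Form a test set $\Sigma$ for $X_A$, using a uniformizer of $R$ and a set $S_0\subseteq R^{sh}$. Since the frame is \'etale, each $x\in\Sigma$ is defined over a finite unramified extension $R_x$ of $R$. It gives a homomorphism, well defined up to conjugation, from the absolute Galois group of the fraction field of $R_x$ to $\Pi$. Let $N_0\subseteq\Pi$ be the closed normal subgroup generated by the images of the inertia subgroups, for $x\in\Sigma$. Then $N_0\subseteq N$, and $N_0$ is normally finitely generated by Lemma~\ref{groups}(b).

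We claim that $N/N_0$ is perfect. If it is not, there is a finite quotient of $\Pi/N_0$ in which the image of $N$ is not perfect. Dividing by the commutator subgroup of that image, we obtain a finite quotient $\Gamma$ of $\Pi/N_0$ in which the image $M$ of $N$ is abelian and nontrivial. Let $Y_\eta\to X_\eta$ be the corresponding $\Gamma$-torsor, and $Y$ the normalization of $X$ in it.

The quotient $Y_\eta/M$ extends to $X$, since $N$ maps trivially to $\Gamma/M$. After base change to $A$, the torsor splits on $\Sigma$, since $N_0$ maps trivially to $\Gamma$. The map $R\to A$ is regular, so $Y_A$ is normal, and Theorem~\ref{test} shows that $Y_A\to X_A$ is \'etale. By faithfully flat descent $Y\to X$ is \'etale. Thus $M$ is trivial, a contradiction.

By Lemma~\ref{groups}(a), $N$ is normally generated by $N_0$ and one more element.

\subsubsection{}\label{fp:regular}
Next we prove the theorem when $X$ is \emph{regular}. Then $X_\eta$ is smooth, so $\Pi$ is finitely presented by Lemma~\ref{groups}(c). For a generic point $\xi$ of the special fiber, let $I_\xi\subseteq\Pi$ be the image of the absolute Galois group of the fraction field of $\Oo^{sh}_{X,\xi}$. By purity, $N$ is the closed normal closure of the finitely many groups $I_\xi$. It suffices to show that the closed normal closure $N_\xi$ of each $I_\xi$ is normally finitely generated.

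Take $X'\to X$ and $\xi'$ as in Lemma~\ref{frameexists}, and let $\rho:\pi_1(X'_\eta)\to\Pi$ be the induced map. The kernel $N'$ of $\pi_1(X'_\eta)\to\pi_1(X')$ is the closed normal closure of $I_{\xi'}$. By \ref{fp:framed}, applied over $R'$, it is normally generated by a finite set $\Phi$.

The fraction field of $\Oo^{sh}_{X',\xi'}$ is finite over that of $\Oo^{sh}_{X,\xi}$. So, for compatible base points, $\rho(I_{\xi'})$ is a subgroup of finite index in $I_\xi$. It follows that $\rho(N')\subseteq N_\xi$, and that $N_\xi$ is normally generated by $\rho(\Phi)$ together with representatives of the finitely many cosets of $\rho(I_{\xi'})$ in $I_\xi$.

\subsubsection{}
Now let $X$ be normal. By de Jong's theorem on Galois alterations \cite[Corollary~5.15]{deJong}, there are a regular integral scheme $X'$, a proper surjective generically finite map $g:X'\to X$, and a finite group $\Delta$ acting on $X'$ over $X$, such that the field of $\Delta$-invariant rational functions on $X'$ is purely inseparable over the function field of $X$. These two fields have characteristic zero, so they are equal. As $X$ is normal,
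\begin{equation}\label{invariants}
(g_*\Oo_{X'})^\Delta=\Oo_X.
\end{equation}

Let $G$ be the fundamental group of the Galois category of $\Delta$-equivariant finite \'etale $X'$-schemes. It is an extension of $\Delta$ by $\pi_1(X')$, so it is finitely presented by \ref{fp:regular}. Pullback gives a map $G\to\pi_1(X)$. This map is surjective: a connected cover of $X$ is integral, so $\Delta$ permutes the components of its pullback transitively.

For a geometric point $x$ of $X$, \eqref{invariants} and the Stein factorization show that $\Delta$ permutes the connected components of the fiber $X'_x$ transitively. So the equivariant finite \'etale $X'_x$-schemes also have a fundamental group $G_x$, which maps to $G$. It is an extension of a finite group by the fundamental group of a component of the proper scheme $X'_x$. Hence it is finitely generated \cite[Exp.~X, 2.9]{SGA1}.

\subsubsection{}\label{fp:descent}
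Let $T\to X'$ be an equivariant cover of degree $m$. Let $\nu_T(x)$ be the number of $\Delta$-orbits of connected components of $T_x$. Equivalently, $\nu_T(x)$ is the number of orbits of $G_x$ on the $G$-set corresponding to $T$. We claim that \emph{$T$ descends to a cover of $X$ if and only if $\nu_T(x)=m$ for all $x$.}

Necessity is clear. Conversely, if $\nu_T(x)=m$, then $T_x$ is equivariantly a disjoint union of $m$ copies of $X'_x$. By proper base change for finite \'etale schemes \cite[Exp.~XII, 5.9~bis]{SGA4}, the same holds over the strict henselization of $X$ at $x$. Consider the algebra of $\Delta$-invariants in the direct image of $\Oo_T$ on $X$. Its formation commutes with flat base change, so by \eqref{invariants} it becomes $(\Oo^{sh}_{X,x})^m$ over each strict henselization. Its spectrum is therefore a cover of $X$, whose pullback to $X'$ is $T$.

\subsubsection{}\label{fp:strata}
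There is a finite partition of $X$ into locally closed subsets, independent of $T$, on each of which $\nu_T$ is constant. By noetherian induction, it suffices to find such a subset which is open and dense in a given integral closed subscheme $Z\subseteq X$.

After a finite extension of the function field of $Z$, the reduction of the generic fiber of $X'\times_XZ\to Z$ is geometrically reduced. Spreading out and shrinking $Z$, we get a finite surjection $Z'\to Z$, with $Z'$ integral, such that $P=(X'\times_XZ')_{\mathrm{red}}$ is flat over $Z'$ with geometrically reduced fibers. For every $T$, the map $T\times_{X'}P\to Z'$ is then proper and flat with geometrically reduced fibers. Its Stein factorization is finite \'etale over $Z'$ \cite[Exp.~X, 1.2]{SGA1} and carries an action of $\Delta$. The number of orbits on its geometric fibers is constant, and this number is $\nu_T$.

\subsubsection{}
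Choose a geometric point $x_i$ in each of the finitely many strata. By \ref{fp:descent} and \ref{fp:strata}, the action of $G$ on a finite set factors through $\pi_1(X)$ if and only if every $G_{x_i}$ acts trivially. So the kernel of $G\to\pi_1(X)$ is the closed normal closure of the images of finitely many finitely generated groups. Hence $\pi_1(X)$ is finitely presented. \hfill$\qed$

\subsection{Remark}
Flatness cannot be omitted, since $\pi_1(\AA^1_{\FF_p})$ is not finitely generated.

\section{\texorpdfstring{The finiteness theorem over $\ZZ$}{The finiteness theorem over Z}}\label{s:global}

By excision, Theorem~\ref{fp} controls the classes on an arithmetic scheme which are killed by covers. For normal schemes this sharpens Theorem~\ref{main}: every class outside a finite subgroup of $H^2$ survives.

\begin{theorem}\label{global}
Let $X$ be a connected normal scheme which is separated, flat and of finite type over $\ZZ$, and let $M$ be a finite $\pi_1(X)$-module. Then $H^2(\pi_1(X),M)$ is finite. Equivalently, only finitely many classes in $H^2(X,M)$ vanish on some cover of $X$.
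\end{theorem}

\begin{proof}
We may assume that the order of $M$ is a power of a prime $p$. The groups $H^i(X[1/p],M)$ are finite. Indeed, the higher direct images of $M$ on $\Spec\ZZ[1/p]$ are constructible \cite[Th.~finitude, 1.1]{SGA45}, and constructible sheaves on $\Spec\ZZ[1/p]$ have finite cohomology groups \cite[II, \S\S2--3]{Milne}. So it suffices to prove that the kernel $Q$ of
\[ H^2(\pi_1(X),M)\to H^2(X[1/p],M) \]
is finite. Let $Z=X\otimes\FF_p$, and let $Q'\subseteq H^2_Z(X,M)$ be the preimage of $Q\subseteq H^2(X,M)$. It surjects onto $Q$ by the localization sequence.

Let $R$ be the henselization of $\ZZ$ at $p$. By \'etale excision and passage to the limit, $H^2_Z(X,M)=H^2_Z(X_R,M)$. We get an exact sequence
\[ H^1(X_R[1/p],M)\to H^2_Z(X,M)\to H^2(X_R,M). \]
The first group is finite, because the fundamental groups of the finitely many components of $X_R[1/p]$ are finitely generated. The image of $Q'$ in the last group consists of classes which vanish on a cover of $X_R$. There are only finitely many such classes, by \ref{hopf}, \ref{presentations} and Theorem~\ref{fp} applied to the components of the normal scheme $X_R$. Hence $Q'$ and $Q$ are finite.
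\end{proof}

\begin{corollary}\label{globalcor}
For $X$ as in Theorem~\ref{global} and every prime $p$, the maximal pro-$p$ quotient $\pi_1(X)^{(p)}$ of $\pi_1(X)$ is a finitely presented pro-$p$ group.
\end{corollary}

\begin{proof}
We have to show that $H^i(\pi_1(X)^{(p)},\FF_p)$ is finite for $i=1,2$. For $i=1$ the group is $H^1(X,\FF_p)$, which injects into the finite group $H^1(X[1/p],\FF_p)$ because $X$ is normal. For $i=2$ it injects into $H^2(\pi_1(X),\FF_p)$, since the kernel of $\pi_1(X)\to\pi_1(X)^{(p)}$ has no quotient of order $p$. Now apply Theorem~\ref{global}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Achinger} P.~Achinger, \emph{$K(\pi,1)$-neighborhoods and comparison theorems}, Compos. Math. \textbf{151} (2015), 1945--1964.

\bibitem{AchingerWild} P.~Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. \textbf{210} (2017), 453--499.

\bibitem{SGA4} M.~Artin, A.~Grothendieck and J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA~4), Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

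\bibitem{ArtinMazur} M.~Artin and B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

\bibitem{BlochKato} S.~Bloch and K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES \textbf{63} (1986), 107--152.

\bibitem{deJong} A.~J.~de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997), 599--621.

\bibitem{SGA45} P.~Deligne, \emph{Cohomologie \'etale (SGA~$4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{Epp} H.~Epp, \emph{Eliminating wild ramification}, Invent. Math. \textbf{19} (1973), 235--249.

\bibitem{ESS} H.~Esnault, M.~Shusterman and V.~Srinivas, \emph{Finite presentation of the tame fundamental group}, Selecta Math. \textbf{28} (2022); arXiv:2102.13424.

\bibitem{Faltings} G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. \textbf{1} (1988), 255--299.

\bibitem{Gatine} F.~Gatine, \emph{Pointwise to global good reduction problems}, arXiv:2610.36291.

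\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA~1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{GuoYang} H.~Guo and Z.~Yang, \emph{Pointwise criteria of $p$-adic local systems}, arXiv:2409.19742.

\bibitem{Hubner} K.~H\"ubner, \emph{Aspherical neighborhoods on arithmetic surfaces: the local case}, arXiv:1702.05736.

\bibitem{KatzLang} N.~Katz and S.~Lang, \emph{Finiteness theorems in geometric classfield theory}, Enseign. Math. \textbf{27} (1981), 285--319.

\bibitem{LSS} M.~Lara, V.~Srinivas and J.~Stix, \emph{Fundamental groups of proper varieties are finitely presented}, arXiv:2303.11161.

\bibitem{Liu} Q.~Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford University Press, 2002.

\bibitem{Lubotzky} A.~Lubotzky, \emph{Pro-finite presentations}, J. Algebra \textbf{242} (2001), 672--690.

\bibitem{Milne} J.~S.~Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

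\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem{Saidi} M.~Sa\"{\i}di, \emph{Wild ramification and a vanishing cycles formula}, arXiv:math/0106248.

\bibitem{Schmidt} A.~Schmidt, \emph{\"Uber Pro-$p$-Fundamentalgruppen markierter arithmetischer Kurven}, J. Reine Angew. Math. \textbf{640} (2010), 203--235.

\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
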